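\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Ot}{\tilde O}
\newcommand{\bG}{\bar G}
\newcommand{\bl}{\bar\lambda}

\title{Deterministic Minimum Cut in Linear Time\\ for All but the Sparsest Weighted Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\sloppy

\begin{abstract}
In 2024, Henzinger, Li, Rao and Wang \cite{HLRW24} showed that a minimum cut of a weighted graph with $n$ vertices and $m$ edges can be found deterministically in time $m\log^{O(1)}n$. We remove every logarithmic factor from the number of edges. Our algorithm is deterministic and exact, and it runs in time $O(m+n\log^c n)$ for an absolute constant $c$. It is therefore optimal once the average degree is at least $\log^c n$. For weighted graphs, linear time was known only with randomization and a constant probability of error.

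The main tool is an order of the vertices in which every near-minimum cut is a union of polylogarithmically many intervals. We compute it from a small fraction of the edges. Given the order, we build a skeleton graph in constant time per edge, and then find the exact optimum with $n\log^{O(1)}n$ prefix-sum queries to the adjacency lists. Neither local flows nor expander decompositions are used.
\end{abstract}

\section{Introduction}

The minimum cut problem asks for a partition of the vertices of an undirected graph into two nonempty sets that minimizes the weight of the edges between them. The fastest algorithms for weighted graphs descend from Karger's randomized $O(m\log^3n)$ algorithm \cite{Kar00}. It samples a sparse \emph{skeleton} of the graph, packs spanning trees into the skeleton, and searches each tree for the best cut containing at most two of its edges. Gawrychowski, Mozes and Weimann reduced the time to $O(m\log^2n)$ \cite{GMW20}. Building on Mukhopadhyay and Nanongkai \cite{MN20}, they also obtained $O(m\log n+n^{1+\epsilon})$ for any fixed $\epsilon>0$ \cite{GMW21}. Recently, Gholami and Hajiaghayi \cite{GH26} reached linear time with constant success probability. Repeating their algorithm to succeed with high probability costs a factor of $\log n$.

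Deterministic algorithms came first for unweighted graphs. Kawarabayashi and Thorup \cite{KT19} achieved near-linear time for simple graphs, Henzinger, Rao and Wang \cite{HRW20} lowered the polylogarithmic factor, and \cite{GH26} gives a deterministic linear-time algorithm for unweighted multigraphs. For weighted graphs, Li \cite{Li21} derandomized the skeleton in time $m^{1+o(1)}$. Henzinger, Li, Rao and Wang \cite{HLRW24} then replaced his expander decomposition by a clustering tailored to minimum cuts. For polynomially bounded weights their running time is $m\log^{O(1)}n$, with a large unspecified exponent. To our knowledge it is the best deterministic bound so far.

In this paper we show that a deterministic algorithm needs only constant time per edge.

\begin{theorem}\label{thm:main}
There is an absolute constant $c$ and a deterministic algorithm that finds a minimum cut of an undirected graph with $n$ vertices, $m$ edges and nonnegative integer weights in time $O(m+n\log^cn)$.
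\end{theorem}

The model is the word RAM, with each weight fitting in a word. The weights need not be polynomially bounded. For $m\ge n\log^cn$ the running time is linear in the size of the input. We are not aware of such a bound for weighted graphs even among algorithms that succeed with high probability.

The statement one would most like is $O(m)$ time at every density, and we do not prove it. For $m<n\log^cn$, Theorem~\ref{thm:main} gives a new proof of the near-linear bound of \cite{HLRW24}. We have chosen parameters to keep the proofs short, so $c$ is large; the values below give $c<1000$.

\subsection{Our techniques and related work}

We keep Karger's outline, but nearly every step in it costs too much. Known deterministic skeleton constructions spend at least polylogarithmic time per edge, and we cannot afford even one pass over the edges for each tree of a packing. Both problems are solved by a single order $\pi$ of the vertices along which every near-minimum cut changes side only polylogarithmically often. Such orders are analogous to the spanning paths of low crossing number of Chazelle and Welzl \cite{CW89}. The difference is that our sets are not known in advance.

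\paragraph{Finding the order.}
The order has to be good only up to polylogarithmic factors, so we may first discard all but a $1/\log^{O(1)}n$ fraction of the edges. From the rest we build a long sequence of spanning trees that cross each near-minimum cut few times on average. As in Chekuri and Quanrud \cite{CQ17}, only the changes between consecutive trees are stored.

There is a circularity to avoid here. Discarding more edges makes the trees worse, so the time we spend on each surviving edge must not depend on the quality of the trees. We achieve this by inserting the vertices in $O(\log n)$ layers, each guided by the order of the earlier ones. The layers come from shortcutting Euler tours and taking a large cut; Lee \cite{Lee26} halves a terminal set in a similar way, by splitting off followed by a maximum cut. All choices are made by pessimistic estimators \cite{Rag88,You95}, as in \cite{Li21}, applied here to pairs of dyadic intervals.

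\paragraph{The skeleton.}
The constructions in \cite{Li21,HLRW24,Lee26} preserve the cuts that have a short description in a hierarchy of clusters, and add a light auxiliary graph to make all other cuts large. We follow this plan with $\pi$ in place of the hierarchy. To spend constant time per edge, we cut $\pi$ into blocks, of which a relevant cut splits only a few. A certificate for mixed vertex and edge connectivity \cite{NI92,EIR98} on the blocks shows that half of the edges matter only when they touch a split block. Those edges can be sampled by Euler tours, and we repeat on the other half.

\paragraph{The exact search.}
Once the adjacency lists are sorted by $\pi$, two near-minimum cuts can be compared exactly in time nearly proportional to the number of vertices on which they differ. We arrange the search in each tree as a tournament whose comparisons move $n\log^{O(1)}n$ vertices in total. It uses the Monge property exploited in \cite{MN20,GMW21}.

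\section{Preliminaries}

\paragraph{Weights.}
The input is $G=(V,E,w)$. In linear time we merge parallel edges, delete loops and edges of weight zero, and test connectivity. So we assume that $G$ is connected and $n-1\le m\le n^2$. For disjoint $A,B\subseteq V$, let $w(A,B)$ be the weight of the edges between them. For any graph or multiset of vertex pairs $F$, let $\partial_FS$ be the weight (or number) of its edges with exactly one endpoint in $S$. A \emph{cut} is a set $\emptyset\ne S\subsetneq V$, and $\lambda$ is the minimum of $\partial_GS$ over all cuts. A cut \emph{2-respects} a tree $T$ on $V$ if $\partial_TS\le2$. Our trees need not be subgraphs of $G$.

We write $\ell=\lceil\log_2n\rceil$ and let $\Ot(\cdot)$ hide a constant power of $\ell$. We assume throughout that $n$ exceeds a sufficiently large absolute constant.

\paragraph{Orders.}
The following notion is central to the paper.

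\begin{definition}[Alternations]
Let $\pi$ be a linear order of a subset of $V$. An \emph{alternation} of $S\subseteq V$ in $\pi$ is a pair of consecutive vertices exactly one of which is in $S$.
\end{definition}

A walk around a tree uses every edge twice, and skipping vertices never adds alternations. This gives the following fact.

\begin{fact}\label{fact:tour}
A set $S$ has at most $2\partial_TS$ alternations in a preorder of a tree $T$. Likewise, it separates at most $2\partial_TS$ consecutive pairs of any cyclic subsequence of an Euler tour of $T$.
\end{fact}

\paragraph{Known tools.}
Besides textbook data structures, we use the following deterministic results.
\begin{enumerate}[(T1)]
\item \emph{Sparse certificates} \cite{NI92}. Given an unweighted multigraph $F$ on $V$ and an integer $D$, one can find in linear time a subgraph $F'$ with at most $nD$ edges such that $\partial_{F'}S\ge\min\{\partial_FS,D\}$ for all $S$.
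\item \emph{Tree packing} \cite{Gab95}. Given a connected unweighted multigraph on $V$ with $M$ edges, one can compute its minimum cut value $\kappa$, and $\kappa$ spanning trees that together use each edge at most twice, in time $O(\kappa M\ell)$.
\item \emph{Dynamic spanning forests} \cite{HDT01}. A maximal forest of a graph can be maintained under edge insertions and deletions in $O(\ell^2)$ amortized time. An edge leaves the forest only when it is deleted, and each update adds at most one edge to the forest.
\item \emph{Euler tours} \cite{Tar97}. Euler tours of the trees of a forest, with one designated visit to each vertex, can be maintained with $O(1)$ splits and concatenations of lists per link or cut.
\item \emph{Top trees} \cite{AHLT05}. A \emph{boundary vertex} of a subtree $C$ of a tree $T$ is a vertex of $C$ incident to an edge of $T$ outside $C$. A \emph{cluster} is a connected subtree with at least one edge and at most two boundary vertices. In $\Ot(n)$ time one can build a binary hierarchy of clusters of height $O(\ell)$. Its root is $T$, its leaves are the edges, and every non-leaf is the union of two children that share exactly one vertex.
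\end{enumerate}

\paragraph{Rounding.}
All steps before the exact search use rounded weights. Let $b$ be the least weight in a maximum spanning tree, which is found in time $O(m+n\ell)$ \cite{FT87}. Then $b\le\lambda\le mb$. From now on we measure weights in units of $b/(1000m)$, so that $1000m\le\lambda\le1000m^2$.

Cap each weight at $2000m^2$, round it down to an integer, and keep only its $11$ leading binary digits. Then replace the edge by one parallel edge for each nonzero digit. With a table of logarithms this takes $O(m)$ time. The result is a multigraph $\bG$ with $O(m)$ edges, whose weights are powers of two and take $O(\ell)$ values. The cap is at least $2\lambda$, rounding costs a cut at most $m\le\lambda/1000$, and truncation costs it at most a $2^{-10}$ fraction. Hence every cut satisfies
\begin{equation}\label{eq:round}
0.998\min\{\partial_GS,2\lambda\}\le\partial_{\bG}S\le\partial_GS .
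\end{equation}
The minimum cut value $\bl$ of $\bG$ lies in $[0.998\lambda,\lambda]$, and in particular $\bl\ge n$.

\begin{definition}
A cut $S$ is \emph{light} if $\partial_{\bG}S\le2\bl$.
\end{definition}

By \eqref{eq:round}, every cut with $\partial_GS\le1.1\lambda$ is light.

\section{Overview of the algorithm}

The algorithm has four parts. We state their guarantees here and derive Theorem~\ref{thm:main} from them. The first part, in Section~\ref{sec:trees}, produces a weak tree packing whose description is much shorter than the input.

\begin{lemma}[Tree sequence]\label{lem:trees}
In time $O(m)+\Ot(n)$ we can compute a power of two $U$ with $\bl\le U\le\ell^7\bl$, and trees $T(0),\dots,T(\theta-1)$ on $V$ with $\theta\le n^{O(1)}$, such that every light cut $S$ satisfies
\[
\frac1\theta\sum_{\tau<\theta}\partial_{T(\tau)}S=O(\ell^6).
\]
The trees are given by $O(m/\ell^4+n)$ time-stamped links and cuts applied to an initially empty forest.
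\end{lemma}

Section~\ref{sec:order} turns this average guarantee into a guarantee for one order. We fix
\[
K=\ell^{20}.
\]

\begin{lemma}[Order]\label{lem:order}
Given the output of Lemma~\ref{lem:trees}, we can compute in time $O(m)+\Ot(n)$ an order $\pi$ of $V$ in which every light cut has at most $K$ alternations.
\end{lemma}

Section~\ref{sec:sparsifier} uses $\pi$ to build the skeleton.

\begin{lemma}[Skeleton]\label{lem:skeleton}
Given $\pi$ and $U$, we can compute in time $O(m)+\Ot(n)$ a connected unweighted multigraph $H$ on $V$, with $\Ot(n)$ edges and minimum cut value $\lambda_H=\Ot(1)$, for which the following holds. Call a cut $S$ a \emph{candidate} if $\partial_HS\le1.03\lambda_H$. Then
\begin{enumerate}
\item every minimum cut of $G$ is a candidate, and
\item every candidate $S$ has $\partial_GS\le1.1\lambda$.
\end{enumerate}
\end{lemma}

We call a cut \emph{short} if it has at most $K$ alternations in $\pi$, and we store it as a list of intervals. Section~\ref{sec:exact} returns to the exact weights.

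\begin{lemma}[Exact search]\label{lem:search}
Given $\pi$, $H$ and $\lambda_H$, and after $O(m)$ preprocessing, each of the following tasks takes $\Ot(n)$ time.
\begin{enumerate}
\item Compare the weights in $G$ of two short cuts.
\item Given a tree $T$ on $V$, return a short cut $S'$ such that $\partial_GS'\le\partial_GS$ for every candidate $S$ that 2-respects $T$. If there is no such candidate, the output may be empty.
\end{enumerate}
\end{lemma}

The algorithm is as follows.
\begin{enumerate}
\item Round $G$ to $\bG$, and compute the tree sequence of Lemma~\ref{lem:trees}.
\item Compute the order $\pi$ of Lemma~\ref{lem:order} and the skeleton $H$ of Lemma~\ref{lem:skeleton}.
\item Apply (T2) to $H$, obtaining $\lambda_H$ and a list of $\lambda_H$ trees.
\item Do the preprocessing of Lemma~\ref{lem:search} once, search each tree, and output the best cut returned.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
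Steps 1 and 2 take $O(m)+\Ot(n)$ time and Step 3 takes $\Ot(n)$. There are $\Ot(1)$ trees, so Step 4 takes $O(m)+\Ot(n)$. A minimum cut $S$ of $G$ is a candidate, so the $\lambda_H$ trees together cross it at most $2.06\lambda_H$ times. Thus $S$ 2-respects one of them, and the search in that tree returns a cut of weight at most $\lambda$.
\end{proof}

\section{A sequence of spanning trees}\label{sec:trees}

In this section we prove Lemma~\ref{lem:trees}. All weights refer to $\bG$, and $M=O(m)$ is its number of edges.

\paragraph{Rounds.}
We maintain a partition of $V$, initially into singletons, and coarsen it in rounds until one part is left. Suppose round $j$ starts with $p\ge2$ parts.
\begin{enumerate}
\item Each part $X$ selects its $\lceil M/(\ell^5p)\rceil$ heaviest outgoing edges, or all of them if it has fewer. Let $y(X)$ be their total weight, and let $E_j$ be the set of all selected edges.
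\item Let $y$ be the $\lceil p/2\rceil$-th largest value of $y(X)$, and set $\theta_j=\lfloor y/8\rfloor$.
\item View $E_j$ as a graph on the parts. For $\tau=0,\dots,\theta_j-1$, take a maximal forest $F_j(\tau)$ among the edges with positive remaining weight, and lower the remaining weight of each of its edges by one.
\item Merge the parts that are connected by edges of $E_j$ whose remaining weight is still positive.
\end{enumerate}
Each round starts again from the full weights.

\begin{claim}
We have $\theta_j\ge\bl/(64\ell^5)$, and the round leaves at most $7p/8$ parts.
\end{claim}
\begin{proof}
At least $\lceil p/2\rceil$ parts have at most $4M/p$ outgoing edges. Each of them selects at least a $1/(4\ell^5)$ fraction of its outgoing weight, and that weight is at least $\bl$. So $y\ge\bl/(4\ell^5)\ge16$, and $\theta_j\ge y/16$.

Step 3 removes at most $\theta_jp\le yp/8$ weight in total. A part with $y(X)\ge y$ that is not merged has lost at least $y$ incident weight, so there are at most $p/4$ such parts. Hence at least $p/4$ parts are merged with another part, and the number of parts drops by at least $p/8$.
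\end{proof}

Thus there are $J=O(\ell)$ rounds, and $\sum_j|E_j|=O(JM/\ell^5+n)=O(m/\ell^4+n)$.

\paragraph{The trees.}
Let $\theta=\min_j\theta_j$. For $\tau<\theta$, let $\Gamma(\tau)$ be the multigraph on $V$ formed by the edges of $F_1(\tau),\dots,F_J(\tau)$. Parts merged in round $j$ are connected in every $F_j(\tau)$, because that forest is maximal. By induction on the rounds, any two vertices in the same part are connected in $\Gamma(\tau)$. So $\Gamma(\tau)$ is connected, and we let $T(\tau)$ be a spanning tree of it.

Within one round, the number of forests containing an edge is at most its weight. Every cut $S$ therefore satisfies
\[
\theta\le\sum_{\tau<\theta}\partial_{T(\tau)}S\le J\,\partial_{\bG}S .
\]
Since $\theta\ge\bl/(64\ell^5)$, the average for a light cut is $O(\ell^6)$. For a minimum cut of $\bG$ we get $\theta\le J\bl$. We can thus take $U$ to be the least power of two that is at least $64\ell^5\theta$.

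\paragraph{Running time.}
Each part keeps its incident edges in $O(\ell)$ linked lists, one per weight. Step 1 scans them from the heaviest, and permanently unlinks any edge that it finds to be internal. Unlinking costs $O(M)$ over all rounds. The rest of the scan, the concatenation of lists and the relabeling of vertices cost $O(|E_j|+n\ell)$ per round.

Step 3 is simulated event by event using (T3). An edge that enters the forest stays there until its weight is exhausted, so its deletion time is known and can be kept in a heap. The forest $F_j(\cdot)$ changes $O(|E_j|)$ times. Finally, we sort the changes of all rounds by time and feed them to another instance of (T3), which maintains $T(\tau)$. This yields $O(m/\ell^4+n)$ links and cuts, at a cost of $O(\ell^2)$ per update. Lemma~\ref{lem:trees} follows.

\section{Guaranteeing few alternations}\label{sec:order}

We now prove Lemma~\ref{lem:order}. We first describe our tool for derandomization. We then divide the vertices into layers and build the order one layer at a time.

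\subsection{Selection with reference orders}

A \emph{menu} consists of a positive integer $A$ and a list of vertex pairs, each labeled by a subinterval of $\{0,\dots,A-1\}$. Its \emph{option} $P(s)$ is the multiset of pairs whose interval contains $s$. The \emph{size} of the menu is the length of the list, and its \emph{width} is the largest number of pairs in an option. Expectations are over a uniformly random $s$. All integers in this section are at most $n^{O(1)}$.

\begin{lemma}[Selection]\label{lem:select}
Suppose we are given $q$ orders of a set $R\subseteq V$, and menus $P_1,P_2,\dots$ of pairs from $R$, with total size $N$ and width at most $z$. In time $O(q(N\ell^3+n))$ we can choose an option $P_i(s_i)$ from each menu so that the following holds for all $a\ge1$ and $S\subseteq V$. If $S$ has at most $a$ alternations in at least one of the orders, then
\[
\sum_i\partial_{P_i(s_i)}S\le2\sum_i\mathbb E\big[\partial_{P_i(s)}S\big]+O(za^2\ell^3).
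\]
\end{lemma}
\begin{proof}
Place a balanced binary tree over each order, and call the leaf sets of its nodes \emph{dyadic intervals}. A \emph{box} is a pair of disjoint dyadic intervals of the same order. It contains the vertex pairs with one end in each interval. There are $O(qn^2)$ boxes, and each pair lies in $O(q\ell^2)$ of them. For a box $B$, let $x_{iB}(s)\in[0,1]$ be the number of pairs of $P_i(s)$ in $B$ divided by $z$, and let $\bar x_{iB}$ be its expectation.

Each box has an integer weight $\phi_B$, initially $1$. We process the menus in turn. For menu $i$ we consider only the boxes that contain one of its pairs. We compute $\phi'_B=\lceil\phi_B/(1+\bar x_{iB})\rceil$, choose $s_i$ to minimize $\sum_B\phi'_Bx_{iB}(s_i)$, and set
\[
\phi_B\gets\big\lceil\phi'_B(1+x_{iB}(s_i))\big\rceil .
\]
The minimum is at most $\sum_B\phi'_B\bar x_{iB}$. So the total weight grows by at most $3$ per box considered, and it stays at most $n^{O(1)}$. On the other hand, $2^x\le1+x\le e^x$ on $[0,1]$, so the final weight of $B$ is at least $2^{\sum_ix_{iB}(s_i)}e^{-\sum_i\bar x_{iB}}$. Therefore
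\[
\sum_ix_{iB}(s_i)\le2\sum_i\bar x_{iB}+O(\ell)\qquad\text{for every box }B.
\]
An order in which $S$ has at most $a$ alternations splits into $O(a\ell)$ dyadic intervals, each on one side of $S$. The pairs separated by $S$ are then a disjoint union of $O(a^2\ell^2)$ boxes. Summing over these boxes and multiplying by $z$ proves the inequality.

We store only the boxes considered so far, in a balanced search tree. The values $\bar x_{iB}$ are computed from the lengths of the labels. To find $s_i$, give each pair the sum of $\phi'_B$ over its boxes and sweep the endpoints of the labels. The time is $O(q\ell^3)$ per pair.
\end{proof}

Note that the running time does not depend on $a$.

\subsection{Layers}

\begin{lemma}\label{lem:layers}
In time $O(m)+\Ot(n)$ we can compute sets $V=R_0\supset R_1\supset\dots\supset R_h=\{r\}$ with $h=O(\ell)$, and for each $u\in R_i\setminus R_{i+1}$ a probability distribution $\mu_u$ on $R_{i+1}$, such that
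\begin{enumerate}
\item the supports have total size $O(m/\ell^3+n\ell)$, and the probabilities in $\mu_u$ have a common denominator $A_u\le\theta$;
\item every light cut $S$ has $\sum_{u\ne r}\epsilon_u(S)\le\ell^8$, where $\epsilon_u(S)$ is the probability that $S$ separates $u$ from a vertex drawn from $\mu_u$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose $R=R_i$ has at least two vertices. Replay the links and cuts of Lemma~\ref{lem:trees}, maintaining Euler tours by (T4). At each time $\tau$, the designated visits put $R$ in a cyclic order. Let $\alpha(u,v)$ be the fraction of times at which $v$ is the successor of $u$. Then $\sum_v\alpha(u,v)=1$ and $\alpha(u,u)=0$.

A split or concatenation changes $O(1)$ successors. We find them in $O(\ell)$ time by storing the tours in balanced trees that count the elements of $R$. So $\alpha$ has $O(m/\ell^4+n)$ nonzero entries and is computed in time $O(m/\ell^3+n\ell)$. By Fact~\ref{fact:tour} and Lemma~\ref{lem:trees}, the pairs separated by a light cut have total $\alpha$-weight $O(\ell^6)$.

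The greedy algorithm for maximum cut splits $R$ so that at least half of the total weight $|R|$ goes between the two sides. One side $X$ then has $\alpha(X,R\setminus X)\ge|R|/4$. Let
\[
X'=\{u\in X:\alpha(u,R\setminus X)\ge1/8\}.
\]
Since $|R|/4\le|X'|+|R|/8$, we have $|X'|\ge|R|/8$. Set $R_{i+1}=R\setminus X'$. For $u\in X'$, let $\mu_u$ be $\alpha(u,\cdot)$ conditioned on $R\setminus X$. Conditioning multiplies probabilities by at most $8$. There are $O(\ell)$ layers, so a light cut has $\sum_u\epsilon_u(S)=O(\ell^7)\le\ell^8$.
\end{proof}

\subsection{Building the order}

We use the parameters
\[
k=\ell^8,\qquad K=k^2\ell^4,\qquad K_1=K^3\ell^4,\qquad t=K_1^2\ell^4 .
\]
For $i=h,h-1,\dots,0$ we construct an order $\pi_i$ of $R_i$. We also give each $u\in R_i\setminus R_{i+1}$ a list of \emph{parents} $p_1(u),\dots,p_t(u)\in R_{i+1}$. Fix any light cut $S$ and write $\epsilon_u=\epsilon_u(S)$; the construction does not depend on $S$. We maintain two invariants.
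\begin{enumerate}
\item[(I1)] $S$ has at most $K$ alternations in $\pi_i$.
\item[(I2)] Among the pairs $\{u,p_j(u)\}$ with $u\in R_i\setminus\{r\}$ and $j\le t$, the number separated by $S$ is at most $t\big(h-i+2\sum_{u\in R_i\setminus\{r\}}\epsilon_u\big)$.
\end{enumerate}
Both are trivial for $i=h$. Assume that they hold for $i+1$, and call the vertices of $R_i\setminus R_{i+1}$ \emph{new}. We first extend the order roughly, then use the rough order to choose parents, and finally use the parents to restore the bound $K$.

For a new vertex $u$ and an integer $z$, the \emph{$z$-list} of $u$ is the sequence of length $zA_u$ that lists each vertex $v$ exactly $zA_u\mu_u(v)$ times, in the order $\pi_{i+1}$. We cut it into $z$ consecutive \emph{segments} of length $A_u$. Equal consecutive entries are stored as one run. If the support of $\mu_u$ has size $d_u$, the segments have $O(d_u+z)$ runs in total.

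\paragraph{Step 1: a rough order.}
Let $z=4K$. For a new vertex $u$ and $0\le s<A_u$, let $v_j(s)$ be entry $s$ of segment $j$ of its $z$-list. We give $u$ the menu whose option $s$ consists of the pairs $\{v_j(s),v_{j+1}(s)\}$ for $1\le j<z$. It has size $O(d_u+z)$ and width at most $z$. The expected number of $j$ for which $S$ separates $v_j(s)$ from $u$ is $z\epsilon_u$. So $S$ separates at most $2z\epsilon_u$ pairs of the option in expectation.

Apply Lemma~\ref{lem:select} to these menus with the single order $\pi_{i+1}$, and let $s_u$ be the choice for $u$. By (I1), $S$ separates at most $4zk+O(zK^2\ell^3)=O(K^3\ell^3)$ chosen pairs. Call $v_1(s_u)$ the \emph{representative} of $u$. We obtain an order $\sigma$ of $R_i$ from $\pi_{i+1}$ by inserting, right after each vertex, all the new vertices that it represents.

\begin{claim}
$S$ has at most $K_1$ alternations in $\sigma$.
\end{claim}
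\begin{proof}
Call $u$ \emph{misplaced} if $S$ separates it from its representative. There are $O(K^3\ell^3)$ vertices whose chosen option contains a separated pair. For any other misplaced $u$, all of $v_1(s_u),\dots,v_z(s_u)$ lie on the side opposite to $u$. By (I1), the entries of the $z$-list on the side of $u$ form at most $K+1$ ranges. These ranges avoid all positions congruent to $s_u$ modulo $A_u$, so each is shorter than $A_u$. Hence $\epsilon_u\ge1-(K+1)/z\ge1/2$, which happens for at most $2k$ vertices.

Without the misplaced vertices, $S$ has as many alternations in $\sigma$ as in $\pi_{i+1}$. Each misplaced vertex adds at most two. The total is $O(K^3\ell^3)\le K_1$.
\end{proof}

\paragraph{Step 2: the parents.}
For each new $u$ and each $j\le t$, form a menu of width one. Its option $s$ pairs $u$ with entry $s$ of segment $j$ of the $t$-list of $u$. The $t$ menus of $u$ have total size $O(d_u+t)$, and $S$ separates $t\epsilon_u$ of their options in expectation. Apply Lemma~\ref{lem:select} with the single order $\sigma$, and let $\{u,p_j(u)\}$ be the chosen pairs. The number separated by $S$ is at most
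\[
2t\sum_{u\text{ new}}\epsilon_u+O(K_1^2\ell^3)\le2t\sum_{u\text{ new}}\epsilon_u+t .
\]
This proves (I2) for $i$.

\paragraph{Step 3: restoring the bound.}
For each $j$, the pairs $\{u,p_j(u)\}$ with $u\in R_i\setminus\{r\}$ form a tree on $R_i$. Since $h\le k$, (I2) shows that these $t$ trees cross $S$ at most $3kt$ times in total. By Fact~\ref{fact:tour}, $S$ has at most $6k$ alternations in the preorder of one of them.

Give each $u\in R_i\setminus\{r\}$ the menu with the $t$ options $\{u,p_j(u)\}$, and apply Lemma~\ref{lem:select} with all $t$ preorders. The chosen pairs again form a tree on $R_i$, and it crosses $S$ at most $6k+O(k^2\ell^3)$ times. Let $\pi_i$ be its preorder. Then $S$ has $O(k^2\ell^3)\le K$ alternations in $\pi_i$, which proves (I1).

\paragraph{Running time.}
Steps 1 and 2 use one order each. Over all layers they take time $O(\ell^3\sum_ud_u)+\Ot(n)=O(m)+\Ot(n)$. Step 3 uses $t$ orders, but it reads only the parents, and takes time $O(nt^2\ell^3)=\Ot(n)$ per layer. Taking $\pi=\pi_0$ proves Lemma~\ref{lem:order}.

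\section{Sparsifier construction}\label{sec:sparsifier}

In this section we prove Lemma~\ref{lem:skeleton}. Let $K_2=\ell^{29}$, and call a cut \emph{tame} if it has at most $K_2$ alternations in $\pi$. We approximate the tame cuts separately in each weight class of $\bG$. The other cuts are handled by adding a path.

\subsection{A certificate on blocks}

Let $F$ be an unweighted multigraph on $V$, which we identify with its edge set, and let $D\ge1$ be an integer. Set
\[
Q=(K_2+1)(D+1),\qquad B=16Q .
\]
Every edge has two \emph{ends}. Sort all $2|F|$ ends by the position of their vertex in $\pi$. Cut the sorted list into \emph{blocks} of $B$ ends, the last possibly smaller.

Given a cut $S$, an end is \emph{red} if its vertex is in $S$ and \emph{blue} otherwise. A block is red or blue if all its ends are, and \emph{split} otherwise. A tame cut splits at most $K_2$ blocks. The next lemma adapts the certificates of \cite{NI92,EIR98}, treating split blocks as failed vertices.

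\begin{lemma}\label{lem:cert}
In time $O(|F|+n)$ we can find $Z\subseteq F$ with $|Z|\le|F|/2$ such that the following holds for every tame cut $S$ with $\partial_ZS\le D$. Every edge of $F\setminus Z$ that crosses $S$ has an end in a split block.
\end{lemma}
\begin{proof}
If there is only one block, take $Z=\emptyset$. Otherwise $|F|>8Q$. View $F$ as a multigraph on the blocks. Discard its loops, and between any two blocks discard all edges beyond the first $D+1$.

Each block $Y$ has a counter $\rho(Y)$, initially $0$. Repeatedly \emph{scan} an unscanned block $X$ of largest counter, as follows. For each retained edge from $X$ to an unscanned block $Y$, if $\rho(Y)<Q$, add the edge to $Z$ and increase $\rho(Y)$ by one. With radix sorting and a bucket queue this takes linear time. Moreover, $|Z|\le Q(2|F|/B+1)\le|F|/2$.

Fix a tame cut $S$ with $\partial_ZS\le D$. Let $\rho_{\rm red}$ and $\rho_{\rm blue}$ be the largest counters among unscanned red and blue blocks, or $0$ if there are none. Let $\Phi$ be the current number of edges in $Z$ between red and blue blocks, plus $D+1$ times the number of split blocks scanned. At all times
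\[
\Phi\le D+K_2(D+1)<Q .
\]
We claim that $\min\{\rho_{\rm red},\rho_{\rm blue}\}\le\Phi$ between scans. Scanning a split block raises every counter by at most $D+1$, so it preserves the claim. Just before a red block is scanned we have $\rho_{\rm blue}\le\rho_{\rm red}$, and hence $\rho_{\rm blue}\le\Phi$. During that scan, every increase of a blue counter also increases $\Phi$. So $\rho_{\rm blue}\le\Phi$ throughout the scan. The case of a blue block is symmetric, and the claim follows.

The same argument shows that while a red or blue block is scanned, no unscanned block of the other color has counter $Q$. So every retained edge between a red and a blue block enters $Z$. No edge between a red and a blue block was discarded either, since otherwise $D+1$ crossing edges would have been retained and put in $Z$.
\end{proof}

\subsection{One weight class}

We use the standard method of halving a graph along Euler tours.

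\begin{fact}\label{fact:halve}
Given a multigraph with $M$ edges and $N$ nodes, loops allowed, and a power of two $\omega$, we can find in time $O(M+N(1+\log\omega))$ a subgraph whose degrees $d'$ satisfy $|\omega d'(x)-d(x)|\le2\omega$ at every node $x$.
\end{fact}
\begin{proof}
Join a new node to all nodes of odd degree. In each component take every second edge of an Euler tour, starting at the new node if it is there, and then delete the new node. Every degree is now within $1$ of half its old value. Repeat $\log_2\omega$ times. The scaled errors add up to at most $2+4+\dots+\omega\le2\omega$, and after $i$ repetitions at most $M/2^i+N$ edges remain.
\end{proof}

\begin{lemma}\label{lem:class}
Given an unweighted multigraph $F$ on $V$ with $n^{O(1)}$ edges and an integer $1\le D\le n^{O(1)}$, we can compute in time $O(|F|)+\Ot(n)$ a subgraph $F'$ with $\Ot(n)$ edges and a power of two $\omega\in[D/(2\ell^{236}),D]$ such that every tame cut $S$ satisfies
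\begin{enumerate}
\item $\omega\,\partial_{F'}S\ge\min\{\partial_FS,D\}-D/\ell^9$, and
\item $\omega\,\partial_{F'}S\le\partial_FS+D/\ell^9$ if $\partial_FS\le D$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $F_0$ be the certificate given by (T1), so $|F_0|\le nD$. If $D<\ell^{236}$, return $F_0$ and $\omega=1$. Otherwise let $\omega$ be the largest power of two that is at most $D/\ell^{236}$, and let $g=\ell^{98}$.

\emph{Construction.}
For $j=0,1,\dots$, let $F_{j+1}$ be the set $Z$ that Lemma~\ref{lem:cert} returns for $F_j$. After $O(\ell)$ rounds this set is empty. In round $j$ we sample $L_j=F_j\setminus F_{j+1}$, using the blocks and the sorted list of ends of $F_j$.

In each block, consider the ends of the edges of $L_j$. Sort them by their own position and cut them into at most $g$ \emph{rows} of at most $\lceil B/g\rceil$ ends. Also sort them by the position of the opposite end of their edge, and cut them in the same way into at most $g$ \emph{columns}. A \emph{cell} is the intersection of a row and a column of one block. Each edge of $L_j$ joins the two cells that contain its ends. Apply Fact~\ref{fact:halve} to this multigraph on the cells, obtaining $L'_j\subseteq L_j$. We return $F'=\bigcup_jL'_j$.

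Each round has $O(n)$ blocks and $O(ng^2)$ cells, so $|L'_j|=O(nD/\omega+ng^2)=\Ot(n)$. With bucket sorting, the round takes time $O(|F_j|)+\Ot(n)$. The sizes $|F_j|$ decrease geometrically, which gives the stated running time.

\emph{Error in one round.}
Let $S$ be tame. We show that
\begin{equation}\label{eq:oneround}
\partial_{F_{j+1}}S\le D\quad\Longrightarrow\quad\big|\omega\,\partial_{L'_j}S-\partial_{L_j}S\big|=O(D/\ell^{11}).
\end{equation}
By Lemma~\ref{lem:cert}, every crossing edge of $L_j$ has an end in a split block. \emph{Mark} that end; if both ends are in split blocks, mark only the red one. Then $\partial_{L_j}S$ and $\partial_{L'_j}S$ count the marked ends of $L_j$ and $L'_j$.

Fix a split block. Whether one of its ends is marked depends only on its color, the color of the opposite end, and whether the opposite end lies in a split block. Along the sorted list, the color changes at most $K_2$ times, and the property of lying in a split block changes at most $2K_2$ times. So outside at most $K_2$ rows and $3K_2$ columns, each cell is either fully marked or fully unmarked. Such a cell contributes an error of at most $2\omega$. Any other cell contributes at most its size plus $2\omega$. Summing over the at most $K_2$ split blocks, the error is at most
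\[
K_2\big(4K_2\lceil B/g\rceil+2\omega g^2\big)=O\big(K_2^3D/g+K_2g^2\omega\big)=O(D/\ell^{11}).
\]

\emph{Total error.}
Let $j$ be the first index with $\partial_{F_{j+1}}S\le D$. Then \eqref{eq:oneround} applies to round $j$ and all later rounds, so $\omega\sum_{i\ge j}\partial_{L'_i}S$ is within $D/\ell^9$ of $\partial_{F_j}S$. If $j>0$ then $\partial_{F_j}S>D$, and if $j=0$ then $\partial_{F_j}S\ge\min\{\partial_FS,D\}$. This proves property 1. If $\partial_FS\le D$ then $j=0$, and property 2 follows.
\end{proof}

\subsection{The final construction}

\begin{proof}[Proof of Lemma~\ref{lem:skeleton}]
Cap the weights of $\bG$ at $2U$. For each of the $O(\ell)$ weights $2^i$, apply Lemma~\ref{lem:class} to the edges of that weight with $D=2U/2^i$, and give the returned edges weight $2^i\omega$. Add the path that visits $V$ in the order $\pi$, giving each of its edges the power of two $\eta\in[U/\ell^{28},2U/\ell^{28})$ as its weight. Call the resulting graph $H'$.

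For a tame cut, the errors of all classes add up to $O(\ell\cdot U/\ell^9)=O(\lambda/\ell)$. Hence
\[
\partial_{H'}S\ge\min\{\partial_{\bG}S,2U\}-O(\lambda/\ell).
\]
A cut that is not tame gets weight more than $K_2\eta\ge2U$ from the path alone. Using \eqref{eq:round} and $U\ge\bl\ge0.998\lambda$, we conclude that every cut satisfies
\begin{equation}\label{eq:lower}
\partial_{H'}S\ge0.99\min\{\partial_GS,2\lambda\}.
\end{equation}
Now let $S$ be a minimum cut of $G$. It is light, so it has at most $K$ alternations, and the path contributes at most $K\eta=O(\lambda/\ell)$. Also $\partial_{\bG}S\le2U$, so property 2 of Lemma~\ref{lem:class} applies in every class. Thus $\partial_{H'}S\le1.01\lambda$.

It follows that the minimum cut value of $H'$ lies in $[0.99\lambda,1.01\lambda]$. Every minimum cut of $G$ is within a factor $1.01/0.99<1.03$ of it. Conversely, a cut within a factor $1.03$ of it has $\partial_{H'}S<1.05\lambda$, and so $\partial_GS\le1.1\lambda$ by \eqref{eq:lower}.

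Finally, $H'$ has $\Ot(n)$ edges, and their weights are powers of two in $[U/\ell^{236},2U]$. We divide all weights by the smallest one and replace each edge by that many parallel edges. The result is $H$.
\end{proof}

\section{From the skeleton to an exact minimum cut}\label{sec:exact}

It remains to prove Lemma~\ref{lem:search}. Recall that every cut with $\partial_GS\le1.1\lambda$, and in particular every candidate, is short.

\subsection{Comparing nearby cuts}

The preprocessing sorts all adjacency lists of $G$ by $\pi$, using one bucket sort, and computes prefix sums of the original weights. For a vertex $u$ and an interval $I$ of $\pi$, binary search then gives $w(u,I)$ in $O(\ell)$ time. The \emph{distance} between two cuts is $\min\{|S\triangle S'|,\,n-|S\triangle S'|\}$.

\begin{lemma}\label{lem:compare}
For short cuts $S,S'$ at distance $d$, we can compute $\partial_GS'-\partial_GS$ in time $\Ot(1+d)$.
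\end{lemma}
\begin{proof}
Complement $S'$ if necessary, so that $|S\triangle S'|=d$. Let $X=S\cap S'$ and $Y=V\setminus(S\cup S')$. Both are unions of $O(K)$ intervals. Only edges with exactly one endpoint in $S\triangle S'$ affect the difference, so
\[
\partial_GS'-\partial_GS=\sum_{u\in S\setminus S'}\big(w(u,X)-w(u,Y)\big)+\sum_{u\in S'\setminus S}\big(w(u,Y)-w(u,X)\big).
\]
Each term takes $O(K\ell)$ time.
\end{proof}

This proves part 1 of Lemma~\ref{lem:search}. For part 2, fix the tree $T$. Given the one or two tree edges that define a cut, we can test in $\Ot(1)$ time whether the cut is short and, if so, list its intervals. To do this, number the vertices by a preorder of $T$, and store the $n-1$ consecutive pairs of $\pi$ as points in a two-dimensional range tree. The cut is a union of $O(1)$ intervals of the preorder, so its alternations in $\pi$ are the points in $O(1)$ disjoint rectangles. We report these points, stopping after $K+1$ of them.

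\subsection{A tournament on clusters}

Build the hierarchy (T5) for $T$. We say that a cut \emph{belongs to} a cluster $C$ if it crosses at most two edges of $T$, all of them in $C$. Its \emph{type} in $C$ is $1$ if it separates two boundary vertices of $C$, and $0$ otherwise.

Every vertex outside $C$ is attached to $C$ through one boundary vertex, and a cut belonging to $C$ puts it on the same side as that vertex. Therefore two cuts of the same type agree on the boundary and outside $C$, after complementing one of them if necessary. In particular, their distance is at most $|V(C)|$, and they also have equal types in the parent of $C$.

We process the clusters bottom-up. For each cluster $C$ and each type we store at most one short cut of that type belonging to $C$, and we maintain the following invariant.
\begin{quote}
If a candidate $S$ belongs to $C$, then a cut of the same type is stored, and its weight in $G$ is at most $\partial_GS$.
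\end{quote}
At the root this is the guarantee of Lemma~\ref{lem:search}. At a leaf we store the cut defined by its edge, if that cut is short.

Let $H_C$ be obtained from $H$ by contracting each vertex outside $C$ into its boundary vertex, deleting loops, and merging parallel edges into weighted ones. We compute it from the graph of the parent cluster. All but at most one of its edges are incident to a non-boundary vertex of $C$, and clusters at the same depth have disjoint sets of non-boundary vertices. Hence
\begin{equation}\label{eq:sizes}
\sum_C\big(|V(C)|+|E(H_C)|\big)=\Ot(n).
\end{equation}

\begin{lemma}\label{lem:merge}
Let $C$ have children $C_1$ and $C_2$. In time $\Ot(|V(C)|+|E(H_C)|)$ we can find $O(\ell)$ short cuts belonging to $C$ with the following property. For each candidate $S$ that belongs to $C$ and crosses an edge of both children, one of these cuts has the same type as $S$ and weight at most $\partial_GS$.
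\end{lemma}

Given this lemma, we take its cuts together with those stored at $C_1$ and $C_2$, and keep the best of each type in $C$. This preserves the invariant, and by Lemma~\ref{lem:compare} it takes time $\Ot(|V(C)|)$. By \eqref{eq:sizes} the total time is $\Ot(n)$. So Lemma~\ref{lem:search} follows from Lemma~\ref{lem:merge}, which we prove next.

\subsection{Cuts with one edge in each child}

Root $T$ at the vertex shared by $C_1$ and $C_2$. For an edge $e$ of $C$, let $A_e\subseteq V$ be the set of vertices below $e$. Let $|e|=|A_e\cap V(C)|$ be the \emph{size} of $e$, and let $\beta(e)$ be the set of boundary vertices of $C$ in $A_e$. Note that $\beta(e)$ determines $A_e\setminus V(C)$. A \emph{chain} is a set of edges on one path to the root; sizes strictly increase along it. For $e\in C_1$ and $f\in C_2$, the sets $A_e$ and $A_f$ are disjoint, and the cut defined by $e$ and $f$ is
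\[
S(e,f)=A_e\cup A_f .
\]

We treat the pairs with $|f|\le|e|$. The other pairs are handled by exchanging the children. We also fix one of the $O(1)$ values of $(\beta(e),\beta(f))$, and let $E_1\subseteq E(C_1)$ and $E_2\subseteq E(C_2)$ be the edges with these values. All cuts $S(e,f)$ with $e\in E_1$ and $f\in E_2$ have the same type, and they differ only inside $C$. We call $f\in E_2$ a \emph{partner} of $e\in E_1$ if $S(e,f)$ is a candidate.

\begin{claim}\label{clm:three}
The edges of a chain in $E_1$ do not have three partners $f_1,f_2,f_3$ with $A_{f_1},A_{f_2},A_{f_3}$ pairwise disjoint.
\end{claim}
\begin{proof}
Suppose that $S_i=S(e_i,f_i)$ is a candidate for $i=1,2,3$, where the $e_i$ lie on a chain and need not be distinct. Let $X_0=S_1\cap S_2\cap S_3$, and let $X_i$ be the set of vertices that lie in $S_i$ only. We use the well-known inequality
\[
\sum_{i=0}^3\partial_GX_i\le\sum_{i=1}^3\partial_GS_i .
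\]
To check it, note that $X_0,\dots,X_3$ partition the vertices lying in an odd number of the $S_i$. An edge counted $0$ or $1$ times on the right is counted equally often on the left, and no edge is counted more than twice on the left.

The set $X_0$ contains the smallest $A_{e_i}$, each other $X_i$ contains $A_{f_i}$, and none contains the root. So all four are cuts, and we get $4\lambda\le3.3\lambda$, a contradiction.
\end{proof}

A partner of $e$ is \emph{lowest} if no other partner of $e$ lies below it. By Claim~\ref{clm:three}, each $e$ has at most two lowest partners.

\begin{claim}
The lowest partners of all $e\in E_1$ can be found in time $\Ot(|V(C)|+|E(H_C)|)$.
\end{claim}
\begin{proof}
We use a sweep as in \cite{Kar00}. Write $w_H(\cdot,\cdot)$ for the number of edges of $H$ between two sets. Then
\[
\partial_HS(e,f)=\partial_HA_e+\partial_HA_f-2w_H(A_e,A_f),
\]
and all these terms can be evaluated in $H_C$. The values $\partial_HA_e$ and $\partial_HA_f$ are computed using lowest common ancestors and subtree sums.

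For a changing set $A$ of non-root vertices of $C_1$, maintain the key $\partial_HA_f-2w_H(A,A_f)$ on each $f\in E_2$. Inserting or deleting a vertex $u$ adds a constant along one path to the root for each edge of $H_C$ from $u$ to $C_2$. Store the keys in a segment tree, ordered by a preorder that visits heavy children first. A path update then takes $O(\ell^2)$ time, and we can find the last key that is at most a given threshold in $O(\ell)$ time. Walk up each heavy path of $C_1$, growing $A$ from the empty set and emptying it afterwards. This makes $A$ equal to each $A_e$ in turn, and inserts each vertex $O(\ell)$ times.

When $A=A_e$, the partners of $e$ are the edges with key at most $1.03\lambda_H-\partial_HA_e$. The last of them in the preorder is lowest. Temporarily add a large number to its key and to those of its ancestors. The last remaining partner, if there is one, is the other lowest partner.
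\end{proof}

\paragraph{Pairs of chains.}
Fix $s\le\ell$, and consider the edges of $E_1$ with size in $[2^s,2^{s+1})$. None of them lies above two incomparable ones. So they form at most $|V(C)|/2^s$ mutually incomparable chains, each with at most $2^s$ edges. Let $P$ be one of these chains.

Collect all lowest partners of edges of $P$ that have size less than $2^{s+1}$. By Claim~\ref{clm:three}, at most two of them have no other collected edge below them. For each of these, let $Q$ be the chain consisting of that edge and its ancestors in $E_2$ of size less than $2^{s+1}$. Let $P_Q$ be the set of edges of $P$ with a lowest partner in $Q$.

Every candidate $S(e,f)$ with $e\in P$ and $|f|\le|e|$ has $e\in P_Q$ and $f\in Q$ for one of these chains. Indeed, $e$ has a lowest partner at or below $f$. That partner was collected, so it lies on some $Q$, and then so does $f$.

\begin{claim}\label{clm:monge}
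In time $\Ot(2^s)$ we can find a cut of minimum weight in $G$ among the cuts $S(e,f)$ with $e\in P_Q$ and $f\in Q$. This cut is short.
\end{claim}
\begin{proof}
Consider the matrix with entries $W(e,f)=\partial_GS(e,f)$, with rows and columns sorted by size. For $|e|<|e'|$ and $|f|<|f'|$,
\[
W(e,f)+W(e',f')-W(e,f')-W(e',f)=-2w(A_{e'}\setminus A_e,\,A_{f'}\setminus A_f)\le0 .
\]
So the column of the leftmost minimum of a row is nondecreasing in the row. Every row contains a candidate. Its minimum is therefore at most $1.1\lambda$, and every cut attaining it is short.

We find the leftmost minimum of the middle row, and recurse on the two sides with the columns restricted accordingly. To scan a row from column $f$ to column $f'$, we skip the entries that are not short, and apply Lemma~\ref{lem:compare} to consecutive short entries. Adding up these differences locates the leftmost minimum. The distances sum to at most $|f'|-|f|$, so the scan takes time $\Ot(1+|f'|-|f|)$.

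At one depth of the recursion, the column ranges overlap only in their endpoints. Hence all row minima are found in time $\Ot(2^s)$. They form a nested sequence of cuts that grows by $O(2^s)$ vertices in total. Applying Lemma~\ref{lem:compare} to consecutive ones finds the best in time $\Ot(2^s)$.
\end{proof}

For a fixed $s$, Claim~\ref{clm:monge} is applied at most $2|V(C)|/2^s$ times. The resulting cuts agree outside $C$, and each contains fewer than $2^{s+2}$ vertices of $C$. So any two are at distance $O(2^s)$, and by Lemma~\ref{lem:compare} we find the best of them in total time $\Ot(|V(C)|)$. We output this cut for each $s$, each value of $(\beta(e),\beta(f))$, and each order of the two children. This proves Lemma~\ref{lem:merge} and completes the proof of Theorem~\ref{thm:main}.

\end{document}
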